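\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{On birationally rigid varieties of prescribed stable birational type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the question whether birational rigidity obstructs stable rationality, and show that it does not. More generally, every complex variety of dimension $m\geq1$ is stably birational to a birationally rigid conic bundle of dimension $m+2$. The examples are fibred in the stably rational surfaces of Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer. The main new ingredient is an effective positivity condition on $2K+\Delta$, where $\Delta$ is the discriminant, which determines the base of every Sarkisov link that changes the conic bundle structure. As an application, we write down stably rational and birationally rigid varieties in every dimension $n\geq3$.
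\end{abstract}

\section{Introduction}

By the minimal model program, every uniruled complex variety is birational to a Mori fibre space $X\to B$. It is then natural to ask how many such structures a given variety has. A birational map between Mori fibre spaces is called \emph{square} if it induces a birational map of the bases and an isomorphism of the generic fibres. Following Corti \cite{Corti00}, we call $X\to B$ \emph{birationally rigid} if for every birational map $\varphi:X\dto X'$ to a Mori fibre space $X'\to B'$ there is a birational self-map $\gamma$ of $X$ such that $\varphi\circ\gamma$ is square. Two varieties are \emph{stably birational} if they become birational after taking products with projective spaces. A variety is \emph{stably rational} if it is stably birational to a point. In dimension at least two we thus have two strengthenings of irrationality:
\[
\text{birationally rigid}\ \Rightarrow\ \text{not rational}\ \Leftarrow\ \text{not stably rational}.
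\]

The first goes back to the 1971 theorem of Iskovskikh--Manin on quartic threefolds \cite{IM}. Sarkisov proved rigidity for standard conic bundles whose discriminant $\Delta$ satisfies $|4K_B+\Delta|\neq\emptyset$ \cite{Sar}. Pukhlikov and others proved it for many Fano hypersurfaces and Fano fibrations, see \cite{Puk}.

The second became accessible for such varieties through Voisin's specialization method \cite{Voi}. Very general members of the classical rigid families turned out to be stably irrational as well. This was shown for quartic threefolds in \cite{CTP}, for hypersurfaces of index one in \cite{Tot}, for conic bundles in \cite{HKT} and for del Pezzo fibrations in \cite{KO}. In 2026, Hotchkiss \cite{Hot} and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} reached very general hypersurfaces of all degrees $\geq4$ and all positive dimensions.

In the opposite direction, Beauville--Colliot-Th\'el\`ene--Sansuc--Swinnerton-Dyer \cite{BCSS} found in 1985 the first stably rational threefolds which are not rational. Tschinkel--Zhang \cite{TZ} recently found stably rational smooth cubic threefolds. In both cases irrationality is detected by the intermediate Jacobian, and cubic threefolds are not rigid. These results leave open whether a birationally rigid complex variety can be stably rational.

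We show that it can, and that rigidity puts no restriction at all on the stable birational type.

\begin{theorem}\label{thm:main}
Let $V$ be a complex variety of dimension $m\geq1$. Then there is a birationally rigid Mori fibre space $X\to B$, with $\dim X=m+2$ and $\dim B=m+1$, such that $X\times\PP^3$ is birational to $V\times\PP^5$.
\end{theorem}

Replacing $V$ by $V\times\PP^k$ gives such an $X$ in every dimension $\geq m+2$. The construction is effective, and for $V=\PP^m$ it yields the following equations.

\begin{corollary}\label{cor:main}
Let $n\geq3$ and $e\geq2(n-1)(8n-15)$ be integers, and put $q=t_1^{3e}+\dots+t_{n-2}^{3e}$. Then the complex $n$-fold
\[
\{\,y^2+(4+27q^2)z^2=x^3+x+q\,\}\subset\mathbb A^{n+1}
\]
is stably rational, and it is birational to a birationally rigid Mori fibre space.
\end{corollary}

\begin{remark}
To our knowledge these are the first complex varieties of dimension $\geq2$ shown to be both stably rational and birationally rigid. The bound $n\geq3$ is optimal, since stably rational complex surfaces are rational. In particular, a birationally rigid variety can be retract rational and can admit a decomposition of the diagonal.
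\end{remark}

\begin{remark}
Our examples are conic bundles, and the self-maps $\gamma$ in the definition of rigidity are used in the proof. We do not decide whether a birationally rigid Fano variety, or a birationally superrigid variety (for which one requires $\gamma=\mathrm{id}$), can be stably rational in dimension $\geq3$.
\end{remark}

\subsection{Outline of the proofs}

Let $F=\C(V)$. We take for $X$ a model of the $F$-surface $y^2-az^2=P(x)$, where $P$ is a cubic polynomial with discriminant $a$. This surface is stably rational over $F$ by \cite{BCSS}. It has only four degenerate fibres, so $4K+\Delta$ is negative on the fibres of $B\dto V$ and Sarkisov's criterion never applies. The divisor $2K+\Delta$, on the other hand, has degree zero on these fibres, and it can be made as positive as we wish in the direction of $V$.

By the Sarkisov program it suffices to understand a single link which changes the conic bundle structure. Such a link lies over a variety $R$ of smaller dimension than the base of the conic bundle, and we argue in three steps:
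\[
-(4K+\Delta)\text{ is ample over }R\ \rightsquigarrow\ \C(R)=F\ \rightsquigarrow\ \text{an involution undoes the link}.
\]
The first step (Section \ref{sec:links}) rests on Sarkisov's formula for $4K+\Delta$ \cite{Sar}. The second (Section \ref{sec:base}) is the main point. For threefolds, the use of $2K+\Delta$ goes back to the work of Iskovskikh and Shokurov on the rationality of conic bundles, see \cite{Isk87}. Tetragonal conic bundles and their links are the subject of recent work of Prokhorov--Shokurov \cite{PS}. The principle that a sufficiently complicated link must lie over a large base appears in the work of Blanc--Lamy--Zimmermann \cite{BLZ}. We obtain an explicit bound in all dimensions by combining a theorem of Han--Jiang--Luo \cite{HJL} with the connectedness theorem. The third step (Section \ref{sec:surfaces}) is classical geometry of quartic del Pezzo surfaces, cf.\ \cite{Isk96}.

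\section{Sarkisov links starting from a conic bundle}\label{sec:links}

In this section we recall the Sarkisov program and derive a numerical constraint on links. Except in Section \ref{sec:surfaces} we work over $\C$. A \emph{contraction} is a surjective morphism with connected fibres between normal projective varieties. It is \emph{extremal} if its relative Picard number is one.

\begin{definition}
A \emph{Mori fibre space} is an extremal contraction $\pi:Y\to B$ such that $Y$ is $\Q$-factorial and terminal, $\dim B<\dim Y$, and $-K_Y$ is $\pi$-ample. It is a \emph{Mori conic bundle} if $\dim B=\dim Y-1$. In this case the generic fibre is a smooth conic and defines a class $\alpha\in\Br(\C(B))[2]$. We write $\Delta_B$ for the sum of the prime divisors of $B$ along which $\alpha$ is ramified.
\end{definition}

The base of a Mori fibre space is $\Q$-factorial \cite[Cor.~3.18]{KM}. A birational map from a Mori conic bundle $Y\to B$ to a Mori fibre space $Y'\to B'$ is square if and only if $\C(B)=\C(B')$ inside the common function field. Indeed, a birational map of smooth projective curves is an isomorphism.

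In the following statement we record only those properties of links which we need.

\begin{theorem}[\cite{HM}; \cite{Corti95} in dimension three]\label{thm:sarkisov}
Every birational map between Mori fibre spaces is a composition of finitely many Sarkisov links. A link from $Y\to B$ to $Y'\to B'$ is of one of the following types.
\begin{enumerate}
\item[(I)] There is a contraction $B'\to B$, and the link is a map over $B$.
\item[(II)] We have $B'=B$, and the link is a map over $B$.
\item[(III)] There is an extremal contraction $B\to R:=B'$. The link is a sequence of flops $Y\dto Y^+$ over $R$, followed by an extremal divisorial contraction $\psi:Y^+\to W:=Y'$ over $R$.
\item[(IV)] There are extremal contractions $B\to R\leftarrow B'$. The link is a sequence of flops $Y\dto Y^+:=Y'$ over $R$. In this case we put $W:=B'$ and write $\psi:Y^+\to W$ for the structure morphism.
\end{enumerate}
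\end{theorem}

In types (III) and (IV), the variety $W$ is $\Q$-factorial, $\rho(W/R)=1$, and $-K_{Y^+}$ is $\psi$-ample. In type (III) the last property holds because $Y'$ is terminal. In these two types, let $D_1$ be the pullback to $Y$ of a general very ample divisor on $B$. Let $D_2$ be the strict transform on $Y$ of the pullback of a general very ample divisor on $W$. Both divisors move in linear systems without fixed components.

\begin{proposition}\label{prop:link}
Consider a link which starts from a Mori conic bundle $\pi:Y\to B$ and is not square. Then the following hold.
\begin{enumerate}
\item[(a)] The link is of type (III) or (IV), and $\dim R<\dim B$.
\item[(b)] The divisor $D_2$ has positive degree on the general fibre of $\pi$, and $-K_Y\equiv_R a_1D_1+a_2D_2$ with $a_1,a_2>0$.
\item[(c)] The divisor $-(4K_B+\Delta_B)$ is ample over $R$.
\end{enumerate}
\end{proposition}

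\begin{proof}
(a) We have $\dim B'\leq\dim Y-1=\dim B$. Hence the contraction $B'\to B$ in type (I) is birational, and links of types (I) and (II) are square. In the other two types, if $B\to R$ is birational, then so is $B'\to R$, and the link is again square.

(b) The flops identify the two-dimensional spaces $N^1(Y/R)_\Q$ and $N^1(Y^+/R)_\Q$. The classes of $D_1$ and $D_2$ are nonzero, since $\rho(B/R)=\rho(W/R)=1$. Let $\gamma_1$ be a general fibre of $\pi$. Let $\gamma_2\subset Y^+$ be a curve contracted by $\psi$, passing through a general point of the exceptional divisor in type (III) and through a general point of $Y^+$ in type (IV). Since the $D_i$ move without fixed components,
\[
D_i\cdot\gamma_i=0,\qquad D_i\cdot\gamma_j\geq0,\qquad K\cdot\gamma_i<0\qquad(i,j\in\{1,2\}).
\]
Suppose that $D_1$ and $D_2$ are proportional. Then $D_2\cdot\gamma_1=0$, so $\C(W)\subset\C(B)$ and the link is of type (IV). Likewise $D_1\cdot\gamma_2=0$ gives $\C(B)\subset\C(W)$. Hence the link is square, a contradiction.

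So $D_1,D_2$ form a basis. As $\gamma_1$ and $\gamma_2$ are nonzero, we get $D_2\cdot\gamma_1>0$ and $D_1\cdot\gamma_2>0$. Intersecting $-K_Y\equiv_Ra_1D_1+a_2D_2$ with $\gamma_2$ and $\gamma_1$ shows that $a_1,a_2>0$.

(c) The singular locus of $Y$ has codimension $\geq3$, and the base locus of $|D_2|$ has codimension $\geq2$. So there is a closed subset $Z\subset B$ of codimension $\geq2$ such that, over $B\setminus Z$, the varieties $B$ and $Y$ are smooth, $\pi$ is flat, and the base locus of $|D_2|$ is finite over its image. This image is a proper closed subset.

Let $C$ be a general complete intersection curve of very ample divisors in a general fibre of $B\to R$. Then $C$ avoids $Z$ and meets $\Delta_B$ transversally. By Bertini's theorem, $C$ and $\Sigma:=\pi^{-1}(C)$ are smooth. The system $|D_2|$ has finitely many base points on $\Sigma$, so $D_1|_\Sigma$ and $D_2|_\Sigma$ are nef. Their product is positive by (b). It follows that $(K_Y|_\Sigma)^2>0$.

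The morphism $\Sigma\to C$ is a conic bundle. If it has $s$ singular fibres, then $K_{\Sigma/C}^2=-s$. By adjunction $K_Y|_\Sigma=K_{\Sigma/C}+\pi^*(K_B|_C)$, and therefore
\[
(K_Y|_\Sigma)^2=-s-4K_B\cdot C.
\]
The fibre over each point of $C\cap\Delta_B$ is singular, because $\alpha$ is unramified wherever $\pi$ is smooth. Hence $s\geq\Delta_B\cdot C$, and $(4K_B+\Delta_B)\cdot C<0$. Since $\rho(B/R)=1$, this proves (c).
\end{proof}

\section{The divisor $2K+\Delta$ and the base of a link}\label{sec:base}

Fix a smooth projective variety $V$ of dimension $m\geq1$ and a very ample divisor $L$ on $V$. Put
\[
F:=\C(V),\qquad\lambda:=16m(m+1).
\]
Let $B$ be a normal projective variety with function field $F(x)$, where $x$ is a variable. Choose a resolution $\mu:\widetilde B\to B$ on which the rational map to $V$ becomes a morphism $\nu:\widetilde B\to V$. The Weil divisor class
\[
H_B:=\mu_*\nu^*L
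\]
does not depend on the resolution.

\begin{definition}\label{def:strong}
A class $\alpha\in\Br(F(x))[2]$ is \emph{strongly ramified} if, for every such $B$, the class $2K_B+\Delta_B-\lambda H_B$ contains an effective Weil divisor. Here $\Delta_B$ is the ramification divisor of $\alpha$ on $B$.
\end{definition}

We need three known results.

\begin{theorem}[Han--Jiang--Luo \cite{HJL}]\label{thm:HJL}
Let $Y\to B$ be a contraction of relative dimension one. Assume that $Y$ is canonical, $-K_Y$ is relatively ample and $K_B$ is $\Q$-Cartier. Then every prime divisor $E$ over $B$ has log discrepancy $A_B(E)\geq\frac12$.
\end{theorem}

\begin{theorem}[Miyaoka--Mori {\cite[Thm.~5]{MM}}]\label{thm:MM}
Let $G$ be a normal projective variety of positive dimension such that $-K_G$ is $\Q$-Cartier and ample. Then through a general point of $G$ there passes a rational curve $\Gamma$ with $-K_G\cdot\Gamma\leq2\dim G$.
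\end{theorem}

\begin{theorem}[Koll\'ar--Shokurov {\cite[Thm.~17.4]{Flips}}]\label{thm:conn}
Let $B\to R$ be a contraction. Let $\Theta$ be an effective $\Q$-divisor on $B$ such that $-(K_B+\Theta)$ is $\Q$-Cartier and ample over $R$. Let $g:\widehat B\to B$ be a log resolution, and write $K_{\widehat B}+\widehat\Theta=g^*(K_B+\Theta)$. Then the union of the components of $\widehat\Theta$ with coefficient $\geq1$ is connected in a neighbourhood of every fibre of $\widehat B\to R$.
\end{theorem}

\begin{proposition}\label{prop:base}
Let $Y\to B$ be a Mori conic bundle with $\C(B)=F(x)$ whose Brauer class is strongly ramified. Let $B\to R$ be an extremal contraction such that $\dim R<\dim B$ and $-(4K_B+\Delta_B)$ is ample over $R$. Then $\C(R)=F$.
\end{proposition}

\begin{proof}
Write $H=H_B$. Choose $\mu$ so that its exceptional locus is a simple normal crossing divisor. For a general member of $|L|$, its pullback under $\nu$ contains no $\mu$-exceptional divisor. Since $B$ is $\Q$-factorial, we get
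\begin{equation}\label{eq:pullback}
\mu^*H=\nu^*L+\sum_E h_EE,\qquad h_E\geq0,
\end{equation}
where $E$ runs through the $\mu$-exceptional prime divisors. This has the following consequence.
\begin{enumerate}
\item[$(*)$] An irreducible curve $\Gamma$ through a general point of $B$ with $H\cdot\Gamma<1$ is contracted by $B\dto V$.
\end{enumerate}

Since $\rho(B/R)=1$ and $B$ is covered by curves contracted in $R$, every effective divisor on $B$ is numerically trivial or ample over $R$. If $H\equiv_R0$, then by $(*)$ the general fibre of $B\to R$ is contracted in $V$, so $F\subset\C(R)$. As $\dim R\leq m$ and $F$ is algebraically closed in $F(x)$, we obtain $\C(R)=F$. We now assume that $H$ is ample over $R$ and derive a contradiction.

\smallskip
\emph{Step 1: the general fibre of $\nu$ has small $H$-degree.} We have
\[
-2K_B-\lambda H=-(4K_B+\Delta_B)+(2K_B+\Delta_B-\lambda H).
\]
The first summand is ample over $R$ and the second is effective. Hence $-K_B\equiv_RrH$ with $r>\lambda/2$. Apply Theorem \ref{thm:MM} to a general fibre of $B\to R$, which has dimension at most $m+1$. We find a curve $\Gamma$ through a general point of $B$ which is contracted in $R$ and satisfies
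\[
H\cdot\Gamma\leq\frac{2(m+1)}r<\frac1{4m}.
\]
By $(*)$, the strict transform of $\Gamma$ is a general fibre $f$ of $\nu$. Thus the general fibres of $\nu$ are contracted in $R$, and
\begin{equation}\label{eq:small}
\sum_Eh_E\,(E\cdot f)=\mu^*H\cdot f<\frac1{4m}.
\end{equation}

In particular $B\to R$ factors through a dominant rational map $V\dto R$. This map is not generically finite. Otherwise $\C(R)=F$, because $\C(R)$ is algebraically closed in $\C(B)$. Then $H$ would not dominate $R$, although it is ample over $R$.

Let $V^\circ\subset V$ be a dense open subset on which $V\dto R$ is defined, and over which $\widetilde B$ and all strata of the exceptional divisor of $\mu$ are smooth or empty. By the above, there are distinct points $v_1,v_2\in V^\circ$ with the same image $o\in R$. Put $f_i:=\nu^{-1}(v_i)$. Both curves are mapped to $o$.

\smallskip
\emph{Step 2: a boundary which is not klt along $f_1$ and $f_2$.} For $i=1,2$ let $L_{i0},\dots,L_{im}$ be general members of $|L|$ through $v_i$. Put
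\[
\Theta_V:=\frac m{m+1}\sum_{i,j}L_{ij},\qquad\Theta:=\mu_*\nu^*\Theta_V\equiv2mH.
\]
Since $r>2m$, the divisor $-(K_B+\Theta)$ is ample over $R$. By \eqref{eq:pullback},
\[
\mu^*(K_B+\Theta)=K_{\widetilde B}+\nu^*\Theta_V+\sum_E\bigl(1-A_B(E)+2mh_E\bigr)E,
\]
and no $E$ is a component of $\nu^*\Theta_V$.

Let $\widehat B\to\widetilde B$ be the blow-up of $f_1\cup f_2$, and let $E_i$ be the divisor over $f_i$. For $m=1$ this means $\widehat B=\widetilde B$ and $E_i=f_i$. The members of $|L|$ through $v_i$ define a base point free system on the blow-up of $V$ at $v_i$. So by Bertini's theorem and the choice of $V^\circ$, the variety $\widehat B$ is a log resolution of $(B,\Theta)$.

The curve $f_i$ has codimension $m$ and lies in no $E$, and $\nu^*\Theta_V$ has multiplicity $m$ along it. The coefficients of $\widehat\Theta$ are therefore as follows:
\begin{itemize}
\item $E_1$ and $E_2$ have coefficient $m-(m-1)=1$;
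\item the strict transform of a $\mu$-exceptional divisor $E$ has coefficient $1-A_B(E)+2mh_E$;
\item all other components have coefficient $m/(m+1)<1$.
\end{itemize}

\smallskip
\emph{Step 3: conclusion.} The divisors $E_1$ and $E_2$ are disjoint and lie in the fibre of $\widehat B\to R$ over $o$. By Theorem \ref{thm:conn}, $E_1$ meets another component of $\widehat\Theta$ with coefficient $\geq1$. This component is the strict transform of a $\mu$-exceptional divisor $E$ with $E\cdot f_1\geq1$ and $2mh_E\geq A_B(E)$. Theorem \ref{thm:HJL} now gives $h_E\geq1/(4m)$. All terms of the sum in \eqref{eq:small} are nonnegative, so this contradicts \eqref{eq:small}.
\end{proof}

\section{Quartic del Pezzo surfaces with two conic bundles}\label{sec:surfaces}

In this section $F$ is any field of characteristic zero. Let $P\in F[x]$ be an irreducible cubic polynomial whose discriminant $a$ is not a square. For the general theory of links between surfaces over $F$ see \cite{Isk96}. We prove the one fact that we need.

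\begin{lemma}\label{lem:surface}
Let $S$ be a smooth del Pezzo surface over $F$. Let $S\to\PP^1_F$ be a conic bundle with Brauer class $(a,P(x))$ whose fibres over closed points are irreducible, and let $f$ be the class of a fibre over an $F$-point. Then $S$ has Picard number two, and its nef cone is spanned by $f$ and $f':=-K_S-f$. Moreover, there is an $F$-automorphism $\sigma$ of $S$ with $\sigma^*f=f'$.
\end{lemma}

\begin{proof}
The Picard number is two because all fibres are irreducible. At a degenerate fibre, the residue of the Brauer class is the quadratic extension over which the fibre splits, and this extension is nontrivial by assumption. So the degenerate fibres lie exactly over the ramification points of $(a,P(x))$. These are $\{P=0\}$ and $\infty$, and both fibres are split by $\sqrt a$. There are thus four degenerate geometric fibres, and $K_S^2=4$. The group $\Pic(\overline S)_\Q$ is spanned by $K_S$ and the components of these fibres. Hence the Galois group acts on it through a faithful action of the Galois group $\mathfrak S_3$ of $P$.

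The anticanonical system embeds $S$ in $\PP^4$ as the base locus of a pencil of quadrics. Over $\overline F$ there are coordinates in which
\[
\overline S=\Bigl\{\sum_{i=1}^5u_i^2=\sum_{i=1}^5c_iu_i^2=0\Bigr\}
\]
with distinct $c_i$. The singular members of the pencil are the five cones $Q_j=\{\sum_i(c_i-c_j)u_i^2=0\}$. The two families of planes on $Q_j$ cut out two pencils of conics on $\overline S$, whose classes add up to $-K_S$. This gives all ten conic classes, and they span $\Pic(\overline S)_\Q$. Say that $f$ and $f'$ belong to $Q_1$. Then $Q_1$ is defined over $F$. The classes $f$ and $f'$ are nef, not proportional and of square zero, so they span the nef cone of $S$.

The group $\mathfrak S_3$ permutes the five cones. If an element of order three fixed all of them, it would fix all ten conic classes and act trivially on $\Pic(\overline S)_\Q$. It therefore fixes exactly two cones, say $Q_1$ and $Q_2$. The subgroup of order three is normal and $Q_1$ is Galois invariant, so $Q_2$ is Galois invariant too.

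Projection from the vertex of $Q_2$ is a double cover of a quadric surface, defined over $F$. Let $\sigma$ be its covering involution. In the above coordinates $\sigma$ changes the sign of $u_2$. It acts as a reflection on the quadratic form in $u_2,\dots,u_5$ which defines $Q_1$. So it exchanges the two families of planes on $Q_1$, that is, $\sigma^*f=f'$.
\end{proof}

\section{Main theorem}

We recall the result which provides the stable birational equivalence.

\begin{theorem}[{\cite[Thm.~1]{BCSS}}]\label{thm:BCSS}
Let $F$ be a field of characteristic zero and $P\in F[x]$ an irreducible cubic polynomial whose discriminant $a$ is not a square. Then the product of $\PP^3_F$ with the surface $y^2-az^2=P(x)$ is $F$-birational to $\PP^5_F$.
\end{theorem}

Shepherd-Barron \cite{SB} showed that $\PP^2_F$ suffices in place of $\PP^3_F$. We will not need this.

Let $V$, $L$, $F$ and $\lambda$ be as in Section \ref{sec:base}.

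\begin{definition}\label{def:construction}
\begin{enumerate}
\item[(i)] Choose $e\geq1$ such that $|(e-\lambda)L+2K_V|\neq\emptyset$, and put $M:=eL$. Let $\tau:T\to V$ be the $\PP^1$-bundle obtained by adding a section at infinity $D_\infty$ to the total space of $\mathcal O_V(M)$. Let $x$ be the tautological section of $\tau^*\mathcal O_V(M)$ on $T\setminus D_\infty$.
\item[(ii)] Choose nonzero sections $p\in H^0(V,2M)$ and $q\in H^0(V,3M)$ whose divisors have no common component and for which
\[
D:=\{x^3+px+q=0\}\subset T\setminus D_\infty
\]
is smooth. By Bertini's theorem, general $p$ and $q$ have these properties.
\item[(iii)] After trivializing $\mathcal O_V(M)$ at the generic point, we have $\C(T)=F(x)$. Put
\[
P:=x^3+px+q\in F[x],\qquad a:=-4p^3-27q^2\in F,\qquad\alpha:=(a,P)\in\Br(F(x)).
\]
We write $\mathcal K$ for the function field of the $F$-surface $y^2-az^2=P(x)$.
\end{enumerate}
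\end{definition}

\begin{lemma}\label{lem:galois}
The polynomial $P$ is irreducible, $a$ is not a square in $F$, and $\alpha$ is ramified along $D$ and along $D_\infty$.
\end{lemma}

\begin{proof}
The class $D\sim3(\tau^*M+D_\infty)$ is base point free and big, and $\dim T\geq2$. So $D$ is connected. As $D$ is smooth, it is irreducible, and hence so is $P$.

Suppose that $a$ is a square. Then $D\to V$ is a Galois cover of degree three, so each fibre consists of one or three points. The discriminant vanishes on a nonempty divisor, since $M$ is ample. Over this divisor $P$ must have a triple root, which forces $p=q=0$ there. This contradicts the choice of $p$ and $q$.

The function $P$ has order $1$ along $D$ and order $-3$ along $D_\infty$. So both residues of $\alpha$ equal the class of $a$. This class is nontrivial in $\C(D_\infty)=F$, and it stays nontrivial in the cubic extension $\C(D)$.
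\end{proof}

\begin{lemma}\label{lem:strong}
The class $\alpha$ is strongly ramified.
\end{lemma}

\begin{proof}
We have $K_T\sim\tau^*(K_V-M)-2D_\infty$. By the choice of $e$ this gives
\[
2K_T+D+D_\infty\sim\tau^*(2K_V+M)\sim\lambda\tau^*L+N
\]
with $N$ effective.

Let $B$ be a normal projective variety with function field $F(x)$. Choose a smooth projective $\widetilde B$ with birational morphisms $\mu:\widetilde B\to B$ and $g:\widetilde B\to T$, and put $\nu=\tau\circ g$. Let $\widetilde D$ be the strict transform of $D+D_\infty$. Since $D+D_\infty$ is a smooth divisor on a smooth variety, the pair $(T,\frac12(D+D_\infty))$ is canonical. Thus
\[
2K_{\widetilde B}+\widetilde D-g^*(2K_T+D+D_\infty)
\]
is effective. Hence $2K_{\widetilde B}+\widetilde D-\lambda\nu^*L$ is linearly equivalent to an effective divisor. By Lemma \ref{lem:galois} we have $\mu_*\widetilde D\leq\Delta_B$, so the claim follows by applying $\mu_*$.
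\end{proof}

\begin{lemma}\label{lem:untwist}
Let $\pi:Y\to B$ be a Mori conic bundle with $\C(Y)=\mathcal K$ and $\C(B)=F(x)$. For every Sarkisov link from $Y\to B$ to $Y'\to B'$ there is an element $g\in\Aut(\mathcal K/F)$ with $\C(B')=g(F(x))$.
\end{lemma}

\begin{proof}
If the link is square, take $g=\mathrm{id}$. Assume that it is not. The generic fibre of $\pi$ has class $\alpha$. By Proposition \ref{prop:link}, Lemma \ref{lem:strong} and Proposition \ref{prop:base}, the link is of type (III) or (IV) and $\C(R)=F$.

Let $S$ be the generic fibre of $Y\to R$. It is a smooth projective surface over $F$, since $Y$ is terminal. The generic fibre of $B\to R$ is $\PP^1_F$, and $\pi$ induces a conic bundle $S\to\PP^1_F$ with class $\alpha$.

The fibres of this conic bundle over closed points are irreducible. Otherwise two prime divisors of $Y$ would dominate the same prime divisor of $B$. Either of them would have degree zero on a general fibre of $\pi$ and positive degree on some curve contracted by $\pi$. This is impossible, as $Y$ is $\Q$-factorial and $\rho(Y/B)=1$. As in the proof of Lemma \ref{lem:surface}, there are then four degenerate geometric fibres, so $K_S^2=4$.

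The divisors $D_1|_S$ and $D_2|_S$ move without fixed components, so they are nef. By Proposition \ref{prop:link}(b), $-K_S$ is positive on every curve which dominates $\PP^1_F$. It is also positive on curves in fibres. Hence $S$ is a del Pezzo surface, and Lemma \ref{lem:surface} applies.

The map $Y\dto Y^+$ is an isomorphism in codimension one. It therefore induces an isomorphism of the generic fibres over $R$, which are normal projective surfaces. So $\psi$ induces a morphism with connected fibres $\psi_F:S\to W_F$ onto the generic fibre of $W\to R$, and $D_2|_S$ is the pullback of an ample divisor on $W_F$. Since $W$ is $\Q$-factorial and $\rho(W/R)=1$, the normal variety $W_F$ has Picard number at most one. Thus $\psi_F$ is not an isomorphism, and the nef divisor $D_2|_S$ is not ample. As $D_2\cdot f>0$, it is a positive multiple of $f'$.

Consequently $W_F$ is a curve, the link is of type (IV), and $\psi_F$ is the conic bundle with fibre class $f'=\sigma^*f$. This means that $\C(B')=F(W_F)=\sigma^*(F(x))$, and we take $g=\sigma^*$.
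\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $V$ is smooth and projective. Choose a very ample divisor $L$ and the data of Definition \ref{def:construction}. Take a smooth projective model of $\mathcal K$ with a morphism to $T$. Its general fibre over $T$ is $\PP^1$. By \cite{BCHM}, a minimal model program over $T$ ends with a Mori fibre space $X\to B$ over $T$. We have $\dim B\leq m+1=\dim T$, and $F(x)$ is algebraically closed in $\mathcal K$. Hence $\C(B)=F(x)$. By Lemma \ref{lem:galois} and Theorem \ref{thm:BCSS}, the variety $X\times\PP^3$ is birational to $V\times\PP^5$.

Let $\varphi:X\dto X'$ be a birational map to a Mori fibre space $X'\to B'$. By Theorem \ref{thm:sarkisov} it factors into links between Mori fibre spaces $X_i\to B_i$, $0\leq i\leq k$, beginning with $X\to B$ and ending with $X'\to B'$. We use these links to identify all the fields $\C(X_i)$ with $\mathcal K$.

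We claim that $\C(B_i)=g_i(F(x))$ for some $g_i\in\Aut(\mathcal K/F)$. For $i=0$ this is clear. Suppose that it holds for $i$. After composing the identifications with $g_i^{-1}$, Lemma \ref{lem:untwist} applies to the next link. It gives $g_i^{-1}(\C(B_{i+1}))=g(F(x))$ for some $g\in\Aut(\mathcal K/F)$, and we put $g_{i+1}=g_ig$.

Let $\gamma$ be the birational self-map of $X$ with $\gamma^*=g_k^{-1}$. Then $(\varphi\circ\gamma)^*\C(B')=F(x)=\C(B)$, so $\varphi\circ\gamma$ is square. Hence $X\to B$ is birationally rigid.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $m=n-2$, let $V=\PP^m$ with coordinates $t_0,\dots,t_m$, and let $L$ be a hyperplane. The condition in Definition \ref{def:construction}(i) reads
\[
e\geq\lambda+2(m+1)=2(m+1)(8m+1)=2(n-1)(8n-15).
\]
Take $p=t_0^{2e}$ and $q=t_1^{3e}+\dots+t_m^{3e}$. These forms have no common factor. At a singular point of $D$, the partial derivatives in $t_1,\dots,t_m$ give $t_1=\dots=t_m=0$. We may then set $t_0=1$, and $x$ would be a multiple root of $x^3+x$, which is impossible. So $D$ is smooth.

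On the chart $t_0=1$ we have $P=x^3+x+q$ and $a=-4-27q^2$. Thus $\mathcal K$ is the function field of the hypersurface in the statement. By the proof of Theorem \ref{thm:main}, this hypersurface is birational to a birationally rigid Mori fibre space and is stably birational to $\PP^m$.
\end{proof}

\end{document}
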